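\documentclass[a4paper, reqno, 12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern, amssymb, hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bV}{\overline{V}}
\newcommand{\lft}{\mathsf{l}}
\newcommand{\rgt}{\mathsf{r}}

\begin{document}
\title[Geometric Parameters of Macdonald Polynomials]{Geometric Parameters of Macdonald--Koornwinder Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
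\subjclass[2020]{Primary 33D80; Secondary 33D52, 17B37, 18M20, 20F36}
\keywords{Zonal spherical function, Macdonald--Koornwinder polynomial, Gelfand pair, quantum symmetric pair, Markov trace}

\begin{abstract}
We prove a converse to Letzter's theorem. For $0<q,t<1$, the Macdonald polynomials of type $\mathsf{A}$ are the zonal spherical functions of a Gelfand pair in some unitary tensor category if and only if their parameters are those of a quantum symmetric pair. For an arbitrary reduced root system, all multiplicities have to be half-integers. For Koornwinder polynomials we determine the possible values of $t$ in every rank. This answers, in the unitary setting, Macdonald's question about a group-like object with two independent parameters: there is none.
\end{abstract}

\maketitle

\section{Introduction}
When Macdonald introduced his polynomials, he asked whether a group-like object depending on both $q$ and $t$ lies behind them \cite{Mac00}. For special parameters, quantum symmetric pairs (QSP) are such objects. Building on \cite{Koo93, NS95, Nou96}, Letzter \cite{Le04} identified their zonal spherical functions (ZSF) with the Macdonald polynomials for $t=q^{m/2}$, where $m$ is a root multiplicity. Schl\"osser \cite{Sch26} extended this to non-reduced root systems and non-standard parameters (for type $\mathsf{FII}$ see \cite{Han26}), and he closes with a list of the Koornwinder polynomials that arise in this way. These results leave open whether other parameters can be reached by other quantum groups.

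We show that they cannot in type $\mathsf{A}$, and that the parameters are quantised in all types. We allow Gelfand pairs in arbitrary unitary tensor categories, which includes all multiplicity-free homogeneous spaces of compact quantum groups. No braiding, no fusion rules and no classical limit are assumed. The only input is the multiplication table of the ZSF.

For $0<q<1$ and $t=q^k$ with $k>0$, the normalised Macdonald polynomials of type $\mathsf{A}_{n-1}$ are the ZSF of such a pair if and only if
\begin{equation}\label{eq-list}
k\in\begin{cases}
\tfrac12\N & n=2,\\
\{\tfrac12,1,2,4\} & n=3,\\
\{\tfrac12,1,2\} & n\ge4.
\end{cases}
\end{equation}
The same condition is necessary for every subdiagram of type $\mathsf{A}_{n-1}$ of any root system (Theorem~\ref{thm-necessary}). For Koornwinder polynomials of rank $n\ge2$ it describes exactly which $t$ occur, and these are the values listed in \cite[\S9]{Sch26} (Theorem~\ref{thm-main}). The realisations in \cite{EK94, OS05} reach other parameters, but they use vector-valued functions and are therefore not covered.

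The list \eqref{eq-list} is that of the simple Euclidean Jordan algebras \cite{JNW34}, and our descent in Section~\ref{sec-descent} is modelled on their Peirce decomposition. Positivity of Markov traces was used to quantise parameters by Wenzl \cite{Wen88, Wen90}. Categories have been reconstructed from their fusion rules in \cite{KW93, TW05}, and Yang--Baxter relations from low-dimensional morphism spaces in \cite{BJL17}; here neither kind of information is available. The braid representations that we find belong to the cubic algebras studied in \cite{TW01, Mar18}. A related finiteness result for the $\mathsf{E}_6$ series of symmetric categories is in \cite{Thu04}. The asymptotic commutation of Cartan projections, which we use in Section~\ref{sec-levi}, appears for particular quantum groups in \cite{VV07, BGN25}.

\subsection{Structure}
Section~\ref{sec-general} defines Gelfand pairs and extracts from them the data that we work with. Section~\ref{sec-cubic} collects facts about self-adjoint braid representations with three eigenvalues.

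In Section~\ref{sec-braiding} we show that in type $\mathsf{A}$ the multiplication table forces the existence of a braid operator with eigenvalues $q,t^{-1},-1$ and a positive Markov trace. In Section~\ref{sec-descent} we construct from any such trace a new one, in which $k$ is replaced by $k-1$.

Section~\ref{sec-levi} reduces arbitrary root systems to type $\mathsf{A}$. In Section~\ref{sec-classification} we obtain \eqref{eq-list} by descending repeatedly.

\section{Definitions and Notation}\label{sec-general}
\subsection{Macdonald--Koornwinder Polynomials}
Let $\Sigma$ be either an irreducible reduced root system with weight lattice $\Lambda$ and parameters $q_\alpha,t_\alpha\in(0,1)$ as in \cite{Mac00}, or the root system $\mathsf{BC}_n$ with $\Lambda=\Z^n$, base $q$ and parameters $(a,b,c,d,t)$ as in \cite{Koo92}, where $0<q,t<1$. In type $\mathsf{A}$ we also allow $\Lambda$ to have a central part, as for $\mathrm{GL}_n$.

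Write $P_\lambda$ ($\lambda\in\Lambda^+$) for the monic symmetric polynomials and $\lambda^*:=-w_0\lambda$. Let $x_0$ be the point of the evaluation formula, i.e.
\[
e^\lambda(x_0)=\prod_{\alpha>0}t_\alpha^{\langle\lambda,\alpha^\vee\rangle/2},\qquad\text{respectively}\qquad x_0=(at^{n-1},\dots,at,a).
\]
We normalise $\langle1,1\rangle=1$ and assume that $P_\lambda(x_0)$ and $\langle P_\lambda,P_\lambda\rangle$ are finite and non-zero; in the reduced case this is automatic. Define
\[
\varphi_\lambda:=\frac{P_\lambda}{P_\lambda(x_0)},\qquad
\varphi_\lambda\varphi_\mu=\sum_\nu c^\nu_{\lambda\mu}\varphi_\nu,\qquad
d_\lambda:=\frac1{c^0_{\lambda\lambda^*}}=\frac{P_\lambda(x_0)^2}{\langle P_\lambda,P_\lambda\rangle}.
\]
Evaluation at $x_0$ and orthogonality give
\begin{equation}\label{eq-hypergroup}
\sum_\nu c^\nu_{\lambda\mu}=1,\qquad \frac{c^\nu_{\lambda\mu}}{d_\nu}=\frac{c^\mu_{\lambda^*\nu}}{d_\mu}.
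\end{equation}

\subsection{Gelfand Pairs}
By a \emph{unitary tensor category} we mean a rigid $C^*$-tensor category with simple unit $\one$, see \cite{NT13}. We write $\Tr$ for its standard trace and $\Tr_i$ for the partial trace over the $i$-th tensor factor.

\begin{definition}
A \emph{Gelfand pair} consists of a unitary tensor category $\mathcal{C}$, a right module $C^*$-category over $\mathcal{C}$, and a simple object $o$ of the latter, such that $\dim\Hom(o,o\otimes V)\le1$ for all simple $V\in\mathcal{C}$. We call $V$ \emph{spherical} if this dimension is $1$.
\end{definition}

Let $(V_\lambda)$ represent the spherical objects, and choose isometries $\xi_\lambda\colon o\to o\otimes V_\lambda$, with $\xi_0=1$ for $V_0=\one$. There are unique morphisms $\Delta^\nu_{\lambda\mu}\colon V_\nu\to V_\lambda\otimes V_\mu$ with
\[
(\xi_\lambda\otimes1)\xi_\mu=\sum_\nu(1\otimes\Delta^\nu_{\lambda\mu})\xi_\nu.
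\]

\begin{definition}\label{def-geometric}
The polynomials $P_\lambda$ are \emph{geometric} if there is a Gelfand pair whose spherical objects can be labelled by $\Lambda^+$ in such a way that $\Delta^{\nu*}_{\lambda\mu}\Delta^\nu_{\lambda\mu}=c^\nu_{\lambda\mu}$.
\end{definition}

\begin{remark}\label{rem-coideal}
Let $\mathbf{B}$ be a right coideal $*$-subalgebra of a Hopf $*$-algebra $\mathbf{U}$. Take for $\mathcal{C}$ a rigid category of finite-dimensional unitary $\mathbf{U}$-modules, and for $o$ the counit of $\mathbf{B}$. Then the $\xi_\lambda$ are the spherical vectors, and the ZSF $x\mapsto\langle\xi_\lambda,x\xi_\lambda\rangle$ have the structure constants $\Delta^{\nu*}_{\lambda\mu}\Delta^\nu_{\lambda\mu}$. So Definition~\ref{def-geometric} says that the ZSF are the $P_\lambda$, with the unit of $\mathbf{U}$ corresponding to $x_0$. This is what happens for QSP.
\end{remark}

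\subsection{Spherical Systems}
We will only use the following data.

\begin{definition}
A \emph{spherical system} for $(P_\lambda)$ consists of pairwise non-isomorphic simple objects $V_\lambda$ ($\lambda\in\Lambda^+$) of a unitary tensor category, with $V_0=\one$ and $\dim V_\lambda=d_\lambda$, and of morphisms $\Delta^\nu_{\lambda\mu}\colon V_\nu\to V_\lambda\otimes V_\mu$ such that $\Delta^\lambda_{0\lambda}=\Delta^\lambda_{\lambda0}=1$ and
\[
\Delta^{\nu*}_{\lambda\mu}\Delta^\nu_{\lambda\mu}=c^\nu_{\lambda\mu},\qquad
\sum_\kappa(\Delta^\kappa_{\lambda\mu}\otimes1)\Delta^\pi_{\kappa\nu}=\sum_\kappa(1\otimes\Delta^\kappa_{\mu\nu})\Delta^\pi_{\lambda\kappa}.
\]
\end{definition}

\begin{lemma}\label{lem-system}
Geometric polynomials have a spherical system.
\end{lemma}
\begin{proof}
Coassociativity follows by expanding a product of three $\xi$'s, so only the dimensions remain. Since $\Delta^0_{\lambda\lambda^*}\neq0$, the object $V_{\lambda^*}$ is dual to $V_\lambda$. Let $(r,\bar r)$ be a standard solution of the conjugate equations. Then $f\mapsto(f^*\otimes1)(1\otimes r)$ is a bijection $\Hom(o,o\otimes V_\lambda)\to\Hom(o,o\otimes V_{\lambda^*})$, whose inverse is given by $\bar r$. If it multiplies squared norms by $\delta$, then $c^0_{\lambda\lambda^*}=\delta/\dim V_\lambda$ and $c^0_{\lambda^*\lambda}=\delta^{-1}/\dim V_\lambda$. These two numbers are equal, so $\delta=1$.
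\end{proof}

Fix a spherical system. For a tensor product $X$ of spherical objects write $\Delta^\nu_X\colon V_\nu\to X$ for the iterated comultiplication, and define
\[
G(X;Y):=\sum_\nu d_\nu^{-1}\Delta_Y^\nu\Delta_X^{\nu*}\in\Hom(X,Y).
\]

\begin{lemma}\label{lem-bending}
The morphisms $r_\lambda:=d_\lambda\Delta^0_{\lambda\lambda^*}$ and $r_{\lambda^*}$ form a standard solution of the conjugate equations. Bending a leg with them turns $G(X;V_{\lambda^*}Y)$ into $G(V_\lambda X;Y)$, and $G(X;YV_{\lambda^*})$ into $G(XV_\lambda;Y)$.
\end{lemma}
\begin{proof}
Fix $\lambda,\nu$ and put $F^\mu:=(r_\lambda^*\otimes1)(1\otimes\Delta^\mu_{\lambda^*\nu})\colon V_\lambda\otimes V_\mu\to V_\nu$. Coassociativity gives $\sum_\mu F^\mu\Delta^\nu_{\lambda\mu}=1$. As $r_\lambda^*r_\lambda=\dim V_\lambda$, bending with $r_\lambda$ preserves $\Tr(f^*f)$, so $\|F^\mu\|^2=c^\mu_{\lambda^*\nu}d_\mu/d_\nu$. By \eqref{eq-hypergroup}, the scalar $F^\mu\Delta^\nu_{\lambda\mu}$ has modulus at most $c^\mu_{\lambda^*\nu}$, and these bounds add up to $1$. Hence equality holds in each Cauchy--Schwarz inequality, i.e.
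\[
F^\mu=\frac{d_\mu}{d_\nu}\Delta^{\nu*}_{\lambda\mu}.
\]
For $\mu=0$ and $\nu=\lambda$ this is the conjugate equation. Inserting it into the definition of $G$ proves the claim about left legs. Right legs are treated in the same way.
\end{proof}

\section{Cubic Braid Representations}\label{sec-cubic}
In this section $q,p$ are positive numbers such that $1,q,p$ are distinct, and $h:=(p-1)(1-q)$.

A \emph{cubic representation} with parameters $(q,p)$ is a sequence of self-adjoint operators $R_1,R_2,\dots$ that satisfy the braid relations and have spectrum in $\{q,p,-1\}$. Write $A_i,B_i$ for the spectral projections of $R_i$ for $q,p$, and define
\[
\Omega_i(z):=hz+(1-z)(qpR_i^{-1}-zR_i).
\]
This is symmetric in $q$ and $p$. On the eigenspaces for $q,p,-1$ it equals $(p-z)(1-qz)$, $(q-z)(1-pz)$ and $-(z-q)(z-p)$, respectively. In particular,
\begin{equation}\label{eq-Omega}
\Omega_i(1)=h,\qquad\Omega_i(q)=(p-q)(1-q^2)A_i,\qquad\Omega_i(p)=(p-q)(p^2-1)B_i.
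\end{equation}
Let $\Pi_M$ be the projection onto the common $q$-eigenspace of $R_1,\dots,R_{M-1}$. The Jucys--Murphy elements $L_1:=1$, $L_{j+1}:=R_jL_jR_j$ are positive and commute with each other. Moreover, $R_i$ commutes with $L_iL_{i+1}$ and with $L_j$ for $j\ne i,i+1$.

\begin{lemma}\label{lem-two-generators}
Let $L$ be positive and invertible with at most three spectral values, let $R$ be self-adjoint with spectrum in $\{q,p,-1\}$, and assume $RLRL=LRLR$. Then the Hilbert space is an orthogonal sum of invariant subspaces $U$ of dimension at most $3$. On each $U$, both operators have simple spectrum, every eigenvector of $L$ is cyclic for $R$, and $(RL)^2$ is a scalar $y^2$ with $y>0$. Furthermore:
\begin{enumerate}
\item if $\dim U=2$, then $R$ has eigenvalues $r,-1$ with $r\in\{q,p\}$, and $y^2=r\det L$;
\item if $\dim U=3$, then $y^3=qp\det L$, and in an eigenbasis of $yL^{-1}$ with eigenvalues $n_a$ we have
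\[
R_{aa}=n_a-\frac{(n_a-q)(n_a-p)(n_a+1)}{\prod_{b\ne a}(n_a-n_b)}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
The operator $(RL)^2$ commutes with $R$ and $L$. Therefore $L$, $RLR$ and the block diagonal part of $R$ with respect to $L$ commute. Let $\xi$ be a joint eigenvector. Then $R^{-1}\xi$ is a multiple of $LR\xi$, so the $R$-invariant space $U:=\operatorname{span}(\xi,R\xi,R^{-1}\xi)$ is spanned by $\xi$ and the components of $R\xi$ in the other two eigenspaces of $L$. Hence $U$ is $L$-invariant and irreducible, and the same argument applies to every eigenvector of $L$ in $U$.

On $U$, the self-adjoint operator $S:=L^{1/2}RL^{1/2}$ satisfies $S^2=y^2$ and has the signature of $R$. It is not scalar unless $\dim U=1$. If $\dim U=2$, we get $\det S=-y^2$, which is (1). If $\dim U=3$, the eigenvalues of $S$ are $y,y,-y$. Then $\det S=-y^3$ and $yL^{-1}-R$ has rank one, and computing $\det(n_a-R)$ gives (2).

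Every point of the joint spectrum is an eigenvalue in an ultrapower of the Hilbert space. By what we have shown, the joint spectrum is therefore finite, and the joint eigenvectors span.
\end{proof}

\begin{lemma}\label{lem-one-row}
Let $M\ge1$, and assume that $q^{2j},q^{j-1},p^2$ are distinct for each $1\le j<M$. Then $\Pi_M=e_2+e_1+e_0$ for projections $e_a$, with $e_2=\Pi_{M+1}$, such that
\[
\Pi_M\Omega_M(z)\Pi_M=\sum_aF_a(z)e_a,\qquad F_a(z):=h\frac{(z-r_a)(z-r_a')}{(1-r_a)(1-r_a')},
\]
and $L_{M+1}e_a=\ell_ae_a$, where
\[
\begin{array}{c|ccc}
a&2&1&0\\\hline
\ell_a&q^{2M}&q^{M-1}&p^2\\
r_a,\ r_a'&p,\ q^{-1}&p,\ q^M&q^M,\ q^{M-1}p^{-1}.
\end{array}
\]
For $M\ge2$, a non-zero vector in $e_a$ generates a module of dimension $3-a$ under $L_M,R_M$. On it, $R_M$ has the first $3-a$ of the eigenvalues $q,-1,p$, and $L_M$ has the first $3-a$ of the eigenvalues $q^{2M-2},q^{M-2},p^2$.
\end{lemma}
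\begin{proof}
For $M=1$ take the spectral projections of $R_1$. Let $M\ge2$. By induction, Lemma~\ref{lem-two-generators} applies to $L_M,R_M$ on the range of $\Pi_{M-1}$, and $\Pi_M$ is the eigenspace of $L_M$ for $q^{2M-2}$. Let $U$ be one of the summands, containing a unit vector $\xi\in\Pi_M$. If $\dim U=1$, then $R_M\xi=q\xi$ by the braid relation.

Let $\dim U=2$. If $M=2$, then $R_1$ is a function of $L_2=R_1^2$, so it preserves $U$ and is conjugate to $R_2$ there. Both thus have spectrum $\{q,-1\}$, as claimed. If $M\ge3$, we apply the case $M=2$ to $R_{M-1},R_M$. By cyclicity it shows that $A_M\xi\ne0$. So $R_M$ has spectrum $\{q,-1\}$ on $U$, and $B_M\xi=0$. Then $\xi$ has no component generating a $3$-dimensional module for $R_{M-1},R_M$, whence $B_{M-1}U=0$. But by induction, $B_{M-1}$ annihilates no non-zero vector of $\Pi_{M-1}$ on which $L_M=p^2$. So the second eigenvalue of $L_M$ on $U$ is $q^{M-2}$.

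Lemma~\ref{lem-two-generators} now gives $\ell_a=y^2q^{2-2M}$. Write $\langle X\rangle:=\langle\xi,X\xi\rangle$. The relation $R_M^{-1}L_{M+1}=L_MR_M$ implies $\ell_a\langle R_M^{-1}\rangle=q^{2M-2}\langle R_M\rangle$. We find
\[
\langle R_M\rangle=q,\qquad-\frac{1-q}{1-q^M},\qquad\frac{h}{(1-q^M)(1-q^{M-1}p^{-1})}
\]
for $a=2,1,0$. The second value comes from the quadratic relation, and the third from Lemma~\ref{lem-two-generators}(2) with $(n_a)=(pq^{1-M},qp,q^{M-1}p^{-1})$. The quadratic polynomial $\langle\Omega_M(z)\rangle$ has leading coefficient $\langle R_M\rangle$, constant term $qp\langle R_M^{-1}\rangle$, and value $h$ at $1$. Hence it is $F_a$.
\end{proof}

Exchanging $q$ and $p$, we obtain the same statement for the $p$-eigenspaces. The case $M=2$ shows in particular that $B_i$ is injective on the range of $B_{i+1}$.

\begin{definition}
A \emph{cubic trace} is an infinite cubic representation together with a faithful normal tracial state $\tau$ on the von Neumann algebra it generates, such that
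\[
\tau(xR_r^{\pm1})=\tau(x)\tau(R_1^{\pm1})
\]
for all $x$ in the algebra generated by $R_1,\dots,R_{r-1}$. Its \emph{polynomial} is $\omega(z):=\tau(\Omega_1(z))$.
\end{definition}

For a cubic trace, Lemma~\ref{lem-one-row} at $z=q^M$ and $z=p$ yields
\begin{equation}\label{eq-weights}
(p-q^M)(1-q^{M+1})\,\tau(\Pi_{M+1})=\omega(q^M)\tau(\Pi_M),\qquad F_0(p)\tau(e_0)=\omega(p)\tau(\Pi_M).
\end{equation}

\section{Reconstruction of the Braiding}\label{sec-braiding}
We now fix a spherical system of type $\mathsf{A}_{n-1}$, $n\ge2$, and label weights by partitions. Put
\[
p:=t^{-1},\quad T:=t^n,\quad u(z):=1-Tz,\quad v(z):=1-qpTz,\quad\omega(z):=\frac{u(z)v(z)}{T}.
\]
The evaluation and norm formulas \cite[VI.6, VI.9]{Mac95} give
\begin{equation}\label{eq-dimension}
d_\lambda=\prod_{\square\in\lambda}\frac{\omega(q^{a'}p^{l'})}{(p^{l+1}-q^a)(p^l-q^{a+1})},
\end{equation}
where $a,l,a',l'$ are the arm, leg, coarm and coleg lengths. By the Pieri rule \cite[VI.6]{Mac95},
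\begin{equation}\label{eq-pieri}
c^{(11)}_{(1)(1)}=\frac{(1-q)\,u(p)}{(p-q)\,u(1)},\qquad
c^{(21)}_{(1)(11)}=\frac{(p^2-1)\,u(q)}{(p^2-q)\,u(1)}.
\end{equation}
Exchanging $q$ and $p$ for fixed $T$ transposes all partitions in \eqref{eq-dimension} and \eqref{eq-pieri}.

Write $V:=V_{(1)}$, $\bV$ for its dual, and $d:=d_{(1)}=\omega(1)/h$. Let $A,B\in\End(V\otimes V)$ be the projections onto the images of $\Delta^{(2)}_{VV}$ and $\Delta^{(11)}_{VV}$. Then
\[
N:=d^2G(VV;VV)=n_AA+n_BB,\qquad n_A=\frac{(1+q)v(1)}{v(q)},\quad n_B=\frac{(1+p)v(1)}{v(p)}.
\]
Define
\[
R:=(1+q)A+(1+p)B-1,
\]
and define $\Omega(z)$ as in Section~\ref{sec-cubic}. A subscript $i$ means that an operator acts on the factors $i,i+1$. Since $V$ is simple, the partial traces of $\Omega(z)$ are scalars. By \eqref{eq-Omega} and \eqref{eq-dimension} they equal $\omega(z)$ at $z=1,q,p$, so
\begin{equation}\label{eq-partial-trace}
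\Tr_1\Omega(z)=\Tr_2\Omega(z)=\omega(z),\qquad\Tr_1R^{\pm1}=\Tr_2R^{\pm1}=(qpT)^{\pm1}.
\end{equation}
Our goal is the braid relation for $R$. The source of all relations is the following consequence of the Pieri rule:
\begin{equation}\label{eq-single-channel}
\text{only $\varphi_{(1)}$ occurs in both $\varphi_{(1)^*}\varphi_{(2)}$ and $\varphi_{(1)^*}\varphi_{(11)}$.}
\end{equation}

Put $f_i:=A_i\Delta^{(21)}_{VVV}$ and $g_i:=B_i\Delta^{(21)}_{VVV}$, so that $f_1+g_1=f_2+g_2$. Let $\mathcal{K}\subset V^{\otimes3}$ be the sum of the images of these four morphisms.

\begin{lemma}\label{lem-K}
The operators $A_i,B_i$ preserve $\mathcal{K}$, and $R_1R_2R_1=R_2R_1R_2$ holds on $\mathcal{K}$. We have $A_2g_1\ne0\ne B_2f_1$. On $\mathcal{K}^\perp$ we have $A_iB_j=0$ for all $i,j\in\{1,2\}$.
\end{lemma}
\begin{proof}
In $A_1G(VVV;VVV)B_2$ only the summand $\nu=(21)$ survives. On the other hand, by Lemma~\ref{lem-bending} we may bend the left input up and the right output down, and expand $G(VV\bV;\bV VV)$ instead. By \eqref{eq-single-channel} only $\nu=(1)$ survives there. Now $\Delta^{(1)}_{\bV VV}=d\,G(V;\bV VV)$ is $d^{-1}N$ with one leg bent, so this summand is $d^{-3}N_1N_2$ with two legs bent. Thus
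\[
d_{(21)}^{-1}f_1g_2^*=n_An_Bd^{-3}A_1B_2.
\]
The same holds with $A,B$ and $f,g$ exchanged, and we may take adjoints. Now $g_j^*g_j$ is the product of the two numbers in \eqref{eq-pieri}, and similarly for $f_j^*f_j$. For $\{i,j\}=\{1,2\}$ we obtain
\[
(1+q)A_ig_j=\frac{p-q^2}{p-q}f_i,\qquad(1+p)B_if_j=\frac{p^2-q}{p-q}g_i.
\]
Together with $f_1+g_1=f_2+g_2$ this proves everything except the braid relation. It also gives
\[
R_2g_1=\frac{p-q^2}{p-q}f_1+\frac{q(1-q)}{p-q}g_1-qg_2=qR_1^{-1}g_2.
\]
So $R_1R_2g_1=qg_2$, and both sides of the braid relation send $g_1$ to $qp\,g_2$. The other three generators of $\mathcal{K}$ are handled by symmetry.
\end{proof}

\begin{lemma}\label{lem-reidemeister}
For all $Y\in\End(V\otimes V)$ we have $\Tr_3(R_2Y_1R_2^{-1})=\Tr_2(Y)\otimes1$.
\end{lemma}
\begin{proof}
For $X\in\End(V\otimes V)$ let $\hat X\colon V\otimes\bV\to\bV\otimes V$ be obtained by bending the left input up and the right output down. For $X,X'$ in the real span of $1,A,B$ put
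\[
Z(X,X'):=\hat X\hat X'^{\,*}\in\End(\bV\otimes V).
\]
In this diagram $X$ and $X'$ are joined along both of their right legs. The claim follows from $Z(R,R^{-1})=1$, which we now prove.

The spherical summands of $V\otimes\bV$ and $\bV\otimes V$ are $\one$ and $V_\theta$, with $\theta$ the highest root. Write $E_0,E_\theta$ for the projections onto them in either order. We have $d^2G(V\bV;V\bV)=dE_0+\gamma E_\theta$ with $\gamma>0$. By Lemma~\ref{lem-bending}, rotation by one leg turns this into the same expression on $\bV\otimes V$. As it turns $dE_0$ into $1$, it turns $\gamma E_\theta$ into $dE_0+\gamma E_\theta-1$.

By \eqref{eq-single-channel}, the morphism $(1\otimes A)G(\bV VV;\bV VV)(1\otimes B)$ is a non-zero multiple of the diagram in which the right output of $B$ is joined to the right input of $A$. Its two $\bV$-legs are the left input of $A$ and the left output of $B$. If we bend them to the same side, Lemma~\ref{lem-bending} shows that they are supported on $E_0+E_\theta$. Their $E_0$-component is $AB=0$. Joining the remaining two right legs produces $Z(A,B)$. So in $Z(A,B)$ this pair of legs is supported on $E_\theta$. Exchanging $A$ and $B$, the same is true for the other pair. Since $V_\theta$ is simple, $Z(A,B)$ is a multiple of the rotation of $E_\theta$:
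\[
Z(A,B)=\lambda\,(dE_0+\gamma E_\theta-1).
\]
On $E_0$, the operator $Z(X,X')$ is the product of the partial traces of $X$ and $X'$. Using $d-1=u(q)u(p)/(Th)$, we get
\[
\lambda=\frac{d_{(2)}d_{(11)}}{d^2(d-1)}=\frac{v(q)v(p)}{T(p-q)^2(1+q)(1+p)}.
\]
In particular $Z(A,B)$ is self-adjoint. Each $Z(1,X)$ is a real multiple of $E_0$. Hence $Z$ is a symmetric bilinear map with self-adjoint values.

Let $E^\perp:=1-E_0-E_\theta$. Then $E^\perp\hat1=0$, and $E^\perp\hat N=0$ by Lemma~\ref{lem-bending}. The linear form $\varrho$ with
\[
\varrho(1)=0,\qquad\varrho(A)=\frac{v(q)}{1+q},\qquad\varrho(B)=-\frac{v(p)}{1+p}
\]
has kernel $\operatorname{span}(1,N)$. By symmetry, $E^\perp Z(X,X')$ depends only on the product $\varrho(X)\varrho(X')$, and the case $(A,B)$ shows that
\[
E^\perp Z(X,X')=\frac{\varrho(X)\varrho(X')}{T(p-q)^2}E^\perp.
\]
As $\varrho(R)=qpT(p-q)$ and $\varrho(R^{-1})=(p-q)/(qp)$, we find $Z(R,R^{-1})=1$ on $E^\perp$. It is also $1$ on $E_0$ by \eqref{eq-partial-trace}. Its trace is $\Tr(RR^{-1})=d^2$, so it is $1$ on $E_\theta$ as well.
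\end{proof}

\begin{theorem}\label{thm-braiding}
The operator $R$ satisfies the braid relation. The normalised traces on $\End(V^{\otimes r})$ define a cubic trace with parameters $(q,t^{-1})$, whose polynomial is a positive multiple of $(1-Tz)(1-qpTz)$.
\end{theorem}
\begin{proof}
The range of $B_1$ is the orthogonal sum of the image of $g_1$, the image of $\Delta^{(111)}_{VVV}$ (absent if $n=2$), and a remainder $\mathcal{O}\subset\mathcal{K}^\perp$. Let $x$ be the restriction of $B_1B_2B_1$ to $\mathcal{O}$, and $\kappa:=p/(1+p)^2$. We show that $x=\kappa$ by computing two moments.

By \eqref{eq-partial-trace} we have $\Tr(B_1\Omega_2(p^2))=d_{(11)}\omega(p^2)$. The summand $V_{(111)}$ contributes $(p^2-q)(p^3-1)d_{(111)}$, which by \eqref{eq-dimension} is the whole amount. The image of $g_1$ contributes nothing. Indeed, Lemma~\ref{lem-one-row} applies on $\mathcal{K}$ with $M=2$ and $q,p$ exchanged, and $A_2g_1\ne0$ shows that $g_1$ lies in $e_0$, where $p^2$ is a root of $F_0$. On $\mathcal{O}$ we have $A_2=0$, so $\Omega_2(p^2)$ compresses to $(p^2-q)(p-1)(1+p)^2(x-\kappa)$. Hence
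\[
\Tr(x-\kappa)=0.
\]

Lemma~\ref{lem-reidemeister} gives $\Tr(B_1R_2B_1R_2^{-1})=\Tr(B_1B_2)$. On $\mathcal{K}$ and on $V_{(111)}$ the braid relation holds, so that $R_2B_1R_2^{-1}=R_1^{-1}B_2R_1$, and the contributions to the two sides agree. What remains is
\[
0=\Tr\big(((1+p)x-1)((1+p^{-1})x-1)-x\big)=\kappa^{-1}\Tr\big((x-1)(x-\kappa)\big).
\]
Together, the two equations give $\Tr((x-\kappa)^2)=0$, so $x=\kappa$.

Now $\kappa^{-1/2}B_2B_1$ maps $\mathcal{O}$ isometrically into the corresponding remainder for $B_2$, which has the same dimension. Therefore
\[
B_1B_2B_1-\kappa B_1=B_2B_1B_2-\kappa B_2\qquad\text{on }\mathcal{K}^\perp,
\]
both sides being $1-\kappa$ times the projection onto $V_{(111)}$. Exchanging $q$ and $p$ gives the same relation for $A$, with $\kappa=q/(1+q)^2$. Since $A_iB_j=0$ on $\mathcal{K}^\perp$, these two Hecke relations imply the braid relation there. The last claim is \eqref{eq-partial-trace}.
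\end{proof}

\section{Descent}\label{sec-descent}
Throughout this section, $\tau$ is a cubic trace on a von Neumann algebra $\mathcal{A}$, and we assume
\begin{equation}\label{eq-hypothesis}
\begin{gathered}
0<q<1<p,\qquad p':=qp\ne1,\\
\omega(z)=C(1-T_1z)(1-T_2z)\quad\text{with }0<T_1,T_2<p^{-1}.
\end{gathered}
\end{equation}
Then $C>0$ because $\omega(1)=h$, and \eqref{eq-weights} shows $\tau(\Pi_M)>0$ for all $M$. We will let $M\to\infty$ and keep only those strands whose Jucys--Murphy elements have the intermediate size $q^M$.

\subsection{Colours}
On $\Pi_M$, the spectrum of $L_{M+1}$ lies in $\{p^2,q^{M-1},q^{2M}\}$. For fixed $i$, the spectrum of $L_{M+i}$ therefore lies within a bounded factor of $\{1,q^M,q^{2M}\}$. Indeed, $RLR-\lambda=R(L-\lambda R^{-2})R$ is invertible whenever $L$ has no spectrum in the convex hull of the spectrum of $\lambda R^{-2}$.

Let $(\mathcal{N},\tau)$ be the tracial ultraproduct of the algebras $\Pi_M\mathcal{A}\Pi_M$ with their normalised traces. In $\mathcal{N}$ we use the following elements:
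\begin{itemize}
\item $R_i$ is the class of $R_{M+i}\Pi_M$;
\item $e^i_a$ is the class of the spectral projection of $L_{M+i}\Pi_M$ for the part of size $q^{aM}$, and we say that there the $i$-th strand has \emph{colour} $a\in\{0,1,2\}$;
\item $\bar L_i$ is the class of $L_{M+i}\sum_aq^{-aM}e^i_a$.
\end{itemize}
Thus $\bar L_1$ equals $p^2,q^{-1},1$ on the colours $0,1,2$. When $i$ is clear, we write $e_{ab}:=e^i_ae^{i+1}_b$. Define
\[
\sigma_i:=\sum_{a,b}e_{ba}R_ie_{ab}.
\]

\begin{lemma}\label{lem-triangular}
\begin{enumerate}
\item $R_i^{\pm1}$ preserves the sum of the colours $i,i+1$ and all other colours. We have $e_{cd}R_ie_{ab}=0$ for $c<b$, and $e_{cd}R_i^{-1}e_{ab}=0$ for $c>b$.
\item $\sigma_i$ is self-adjoint with inverse $\sum e_{ba}R_i^{-1}e_{ab}$, and $\bar L_{i+1}=\sigma_i\bar L_i\sigma_i$.
\item Conjugation by $\sigma_i\sigma_{i+1}$ maps $R_i,e_a^i,e_a^{i+1}$ to $R_{i+1},e_a^{i+1},e_a^{i+2}$. In particular, the $\sigma_i$ satisfy the braid relations.
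\end{enumerate}
\end{lemma}
\begin{proof}
The first claim follows from the commutation properties of the $L_j$. Before passing to the limit, $R_{M+i}^{-1}L_{M+i+1}=L_{M+i}R_{M+i}$ reads
\[
q^{bM}\,e_{cd}R_i^{-1}e_{ab}\,\bar L_{i+1}=q^{cM}\,\bar L_i\,e_{cd}R_ie_{ab}.
\]
For $c\ne b$ this gives the rest of (1). By (1), only $\sigma_i$ contributes to the colour-preserving part of $R_i^{-1}R_i=1$. Together with the case $c=b$, this gives (2).

For (3), take the part of $R_iR_{i+1}R_i=R_{i+1}R_iR_{i+1}$ in which the outgoing colour $i$ equals the incoming colour $i+2$. By (1), it reads $\sigma_i\sigma_{i+1}R_i=R_{i+1}\sigma_i\sigma_{i+1}$.
\end{proof}

\begin{lemma}\label{lem-blocks}
For every $i$ the following hold.
\begin{enumerate}
\item $e_{12}R_i^{-1}e_{12}=(q^{-1}-1)e_{12}$, and $\sigma_i^2=q$ on $e_{12}+e_{21}$.
\item On $e_{01}$, the spectrum of $\sigma_i^2$ lies in $\{q,p\}$.
\item On $e_{11}$, the spectrum of $\sigma_i$ lies in $\{q,p',-1\}$. Its spectral projection $B'_i$ for $p'$ satisfies $U_iU_i^*=B_i'$ and $U_i^*U_i=e_{20}$, where $U_i$ is a multiple of $e_{11}R_ie_{20}$.
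\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem-triangular}(3) we may take $i=1$. For finite $M$ we decompose $\Pi_M$ under $L_{M+1},R_{M+1}$ by Lemma~\ref{lem-two-generators}. The summands in which the first colour takes the value $2$ are those of Lemma~\ref{lem-one-row} for $M+1$. They have dimensions $1,2,3$ and colour sums $4,3,2$. Any other summand either has dimension $2$ and colour sum $1$, or has dimension $1$ and two equal colours.

For colour sum $3$ we thus have $(R_1-q)(R_1+1)=0$. Since $e_{12}R_1e_{12}=0$ in the limit, this gives (1). For colour sum $1$, Lemma~\ref{lem-two-generators}(1) shows that $\bar L_2$ takes the values $r/q$ with $r\in\{q,p\}$ on $e_{01}$. There $\bar L_2=q^{-1}\sigma_1^2$, which gives (2).

Now consider colour sum $2$. Vectors whose first colour is $1$ are annihilated by $B_M$, so they do not lie in the range of $B_{M+1}$. Hence $R_1\in\{q,-1\}$ on the $1$-dimensional summands. On the $3$-dimensional summands we have $(n_a)=(pq^{-M},qp,q^Mp^{-1})$, so the diagonal entry of $R_1$ at $e_{11}$ tends to $p'$ by Lemma~\ref{lem-two-generators}(2). The entry linking $e_{11}$ with $e_{02}$ tends to $0$. As $p'$ is not an eigenvalue of $R_1$, the entry linking $e_{11}$ with $e_{20}$ has a non-zero limit in absolute value. This is (3).
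\end{proof}

\subsection{The New Trace}
By \eqref{eq-weights}, the traces $w_a:=\tau(e^1_a)$ are
\begin{equation}\label{eq-w}
w_2=\frac{\omega(0)}p,\qquad w_0=\frac{\omega(p)}{hp^2},\qquad w_1=1-w_0-w_2.
\end{equation}

\begin{lemma}\label{lem-independence}
Let $x$ lie in the algebra generated by $R_1,\dots,R_{r-1}$ and the $e^j_a$ with $j\le r$. Then $\tau(xe_a^{r+1})=w_a\tau(x)$ and $\tau(xR_r^{-1})=q^{-1}w_2\tau(x)$.
\end{lemma}
\begin{proof}
The second claim is the Markov property, because $\omega(0)=qp\,\tau(R_1^{-1})$. For the first, put $W:=R_{M+r}\cdots R_{M+1}$ for finite $M$. Then
\[
WR_M^{\pm1}W^{-1}=(R_{M+r-1}\cdots R_M)^{-1}R_{M+r}^{\pm1}(R_{M+r-1}\cdots R_M).
\]
By Lemma~\ref{lem-one-row}, $e_a^1$ is a linear combination of $\Pi_M$ and $\Pi_MR_M^{\pm1}\Pi_M$. The Markov property therefore gives $\tau(xWe_a^1W^{-1})=w_a\tau(x)$ in $\mathcal{N}$.

We may assume that $x=exe$, where $e$ prescribes the first $r$ colours. By Lemma~\ref{lem-triangular}(1), the colour of the strand that is moved by $W^{-1}$ and then by $W$ can only decrease. It has to return to its initial value, because the total colour is preserved. Hence $eWe_a^1W^{-1}e=ee_a^{r+1}$.
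\end{proof}

We have $w_0,w_2>0$, and $w_1^2\ge\tau(B_1')=w_0w_2>0$. Put $e(r):=e^1_1\cdots e^r_1$. For a polynomial $x$ in $\sigma_1^{\pm1},\dots,\sigma_{r-1}^{\pm1}$ define
\[
\tau'(x):=w_1^{-r}\tau(xe(r)).
\]
By Lemma~\ref{lem-independence} this does not depend on $r$. So $\tau'$ is a tracial state, and by Lemma~\ref{lem-blocks}(3) its GNS representation is cubic with parameters $(q,p')$. We mark the objects belonging to it with a prime.

\begin{proposition}\label{prop-new-trace}
$\tau'$ is a cubic trace, with $\tau'(\sigma_1^{-1})=w_2/w_1$ and $\tau'(B_1')=w_0w_2/w_1^2$.
\end{proposition}
\begin{proof}
Let $x,y$ be polynomials in $\sigma_1^{\pm1},\dots,\sigma_{r-1}^{\pm1}$. By Lemmas~\ref{lem-triangular}(1) and \ref{lem-blocks}(1),
\[
e_1^rR_r^{-1}e_1^r=\sigma_r^{-1}e_{11}+(q^{-1}-1)e_{12}.
\]
Multiplying by $xe(r)$ and using Lemma~\ref{lem-independence}, we get
\begin{equation}\label{eq-half-markov}
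\tau'(x\sigma_r^{-1})=\frac{w_2}{w_1}\tau'(x).
\end{equation}
Since $1,\sigma_r^{-1},B_r'$ span the algebra generated by $\sigma_r$, it remains to prove the Markov property for $B_r'$.

We first derive the exchange move (cf.\ \cite{BW00}) from \eqref{eq-half-markov}. With $a:=\sigma_r$ and $b:=\sigma_{r+1}$, the braid relation gives $a^{-1}b^{-1}a^2=b^2a^{-1}b^{-1}$, and the same with $a,b$ exchanged. As $b$ commutes with $x$ and $y$,
\[
\tau'(xa^{-1}b^{-1}a^2ya^{-1})=\tau'(xa^{-1}yb^{-1}a^{-1}b^2)=\tau'(xa^{-1}ya^2b^{-1}a^{-1}).
\]
Removing $b^{-1}$ from the outer terms by \eqref{eq-half-markov}, we obtain
\begin{equation}\label{eq-exchange}
\tau'(x\sigma_ry\sigma_r^{-1})=\tau'(x\sigma_r^{-1}y\sigma_r).
\end{equation}

Let $r\ge2$, $s:=\sigma_{r-1}$ and $\psi(x):=\tau'(xB_r')$. The braid relation gives
\[
\psi(s^{\pm1}xs^{\mp1})=\tau'(x\sigma_r^{\pm1}B'_{r-1}\sigma_r^{\mp1}),
\]
so $\psi\circ\Ad(s)^2=\psi$ by \eqref{eq-exchange}. The eigenvalues of $\Ad(s)$ are ratios of $q,p',-1$. None of them is $-1$, since $q\ne1\ne p'$. Hence $\psi\circ\Ad(s)=\psi$.

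Now let $x$ involve only $\sigma_1,\dots,\sigma_{r-2}$. It commutes with $\sigma_r$, so $\psi(x)=\psi(sxs^{-1})=\tau'(xB'_{r-1})$. It also commutes with $U_r$, so in $\psi(x)$ we may replace $B_r'$ by $e^r_2e^{r+1}_0$. Lemma~\ref{lem-independence} then gives $\psi(x)=w_0w_2w_1^{-2}\tau'(x)$.
\end{proof}

\begin{theorem}\label{thm-descent}
Assume \eqref{eq-hypothesis}. After possibly exchanging $T_1$ and $T_2$, we have
\[
T_2=qpT_1,
\]
and there is a cubic trace with parameters $(q,p')$ whose polynomial is a positive multiple of $(1-p'^{-2}z)(1-pT_1z)$. If $p'<1$, then $p'^2=q$.
\end{theorem}
\begin{proof}
We first show $\omega'(p'^2)=0$. On $e(3)$ we have $L_3'=\sigma_2\sigma_1^2\sigma_2=q\bar L_3$. The partial isometry $U_1$ commutes with $\bar L_3$ and identifies $B_1'e^3_1$ with $e^1_2e^2_0e^3_1$. There we have $q\bar L_3=q\sigma_2^2$ by Lemma~\ref{lem-blocks}(1). By Lemma~\ref{lem-blocks}(2), the spectrum of $L_3'$ on $B_1'$ thus lies in $\{q^2,p'\}$.

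Lemma~\ref{lem-one-row}, with $M=2$ and the two parameters exchanged, gives
\[
B_1'\Omega_2'(p'^2)B_1'=(q-p'^2)(1-p'^3)\,e
\]
for a projection $e$ on which $L_3'=p'^4$. If $p'^2\ne q$, then $p'^4\notin\{q^2,p'\}$, and $e=0$. In either case the right-hand side vanishes. Taking the trace yields $\omega'(p'^2)=0$.

Put $D:=1+p'-p(T_1+T_2)$. Then \eqref{eq-w} reads
\[
w_2=\frac Cp,\qquad w_1=\frac{CD}{p^2(1-q)},\qquad w_0=\frac{C(1-pT_1)(1-pT_2)}{hp^2}.
\]
By Proposition~\ref{prop-new-trace}, $\omega'(0)=qp'w_2/w_1=p'^2(1-q)/D>0$. So we can write $\omega'(z)=\omega'(0)(1-p'^{-2}z)(1-T'z)$. By \eqref{eq-Omega},
\[
\omega'(1)=(p'-1)(1-q),\qquad\omega'(p')=(p'-q)(p'^2-1)\frac{w_0w_2}{w_1^2}.
\]
These two equations simplify to
\[
T'+p'T'=pT_1+pT_2,\qquad(1-T')(1-p'T')=(1-pT_1)(1-pT_2).
\]
Hence $\{T',p'T'\}=\{pT_1,pT_2\}$, which proves the first two claims.

Finally, let $p'<1$; note that $p'>q$. By \eqref{eq-Omega} we have $\omega'(q)\ge0$, so $p'^2\ge q$. Suppose $p'^2>q$. Then Lemma~\ref{lem-one-row} applies to $\tau'$ with $M=3$. The values $\omega'(q)$, $\omega'(q^2)$, $\omega'(p')$ are non-zero, so $e_0\ne0$ by \eqref{eq-weights}. On $e_0$, the positive operator $\Omega'_3(q)$ compresses to
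\[
(p'-1)(1-q)\frac{(q-q^3)(q-q^2/p')}{(1-q^3)(1-q^2/p')}<0,
\]
a contradiction.
\end{proof}

\section{Levi Reduction}\label{sec-levi}
We return to a general $\Sigma$ and assume that $(P_\lambda)$ has a spherical system. Let $J$ be a set of simple roots spanning a subsystem of type $\mathsf{A}_{n-1}$. For $\mathsf{BC}_n$ we take the roots $\epsilon_i-\epsilon_{i+1}$. A superscript $J$ refers to the Macdonald polynomials for $J$ on the lattice $\Lambda$. Fix $\zeta\in\Lambda^+$ that is orthogonal to exactly those simple roots which lie in $J$.

\begin{lemma}\label{lem-asymptotics}
There are constants $C,C'>0$ and a positive character $\chi$ of $\Lambda/\Z J$ with the following property. For $J$-dominant $\lambda,\mu,\nu$ with $\lambda+\mu-\nu\in\Z J$, and $a,b\ge1$, we have
\[
d_{\mu+N\zeta}\sim C\chi(\mu+N\zeta)\,d^J_\mu,\qquad
c^{\nu+(a+b)N\zeta}_{\lambda+aN\zeta,\,\mu+bN\zeta}\to C'c^{J,\nu}_{\lambda\mu}\qquad(N\to\infty).
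\]
\end{lemma}
\begin{proof}
The terms of $P_\lambda$ with exponent in $\lambda+\Z J$ add up to $P_\lambda^J$. To see this, recall from \cite[\S\S5--6]{Mac00} and \cite{Koo92} that for generic parameters, $P_\lambda$ is the unique eigenfunction with leading term $e^\lambda$ of a difference operator built from orbits of minuscule or quasi-minuscule coweights. Expand its coefficients in the $e^{-\alpha}$ for simple $\alpha$, and put $e^{-\alpha}=0$ for $\alpha\notin J$. The factors belonging to roots outside $\Z J$ become constants. Splitting the orbits into orbits of the Weyl group of $J$, we are left with a linear combination of $1$ and operators of the same kind for $J$. These have $P_\lambda^J$ as an eigenfunction. By rationality, the statement holds for all parameters.

So the structure constants in question agree in the monic normalisation. The evaluation and norm formulas \cite[Ch.~5]{Mac03} are products over the positive roots. The factors for roots in $\Z J$ give the formulas for $J$. The other factors give a character of $\Lambda/\Z J$, times expressions with finite non-zero limits that do not depend on $\mu$. Positivity follows from that of the $d_\lambda$ and $c^\nu_{\lambda\mu}$.
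\end{proof}

\begin{proposition}\label{prop-levi}
The polynomials $P^J_\mu$ have a spherical system.
\end{proposition}
\begin{proof}
For $J$-dominant $\mu$ and $a\ge1$, let $V_{\mu,a}$ be the sequence $(V_{\mu+aN\zeta})_N$; we call $a$ its degree. We form a monoidal $C^*$-category from tensor products of these sequences and their subobjects. Morphisms between objects of total degree $a$ are bounded sequences $(f_N)$, modulo those with $\chi(\zeta)^{-aN}\Tr(f_N^*f_N)\to0$ along a fixed free ultrafilter. By Lemma~\ref{lem-asymptotics}, the $V_{\mu,a}$ are simple, and they are pairwise non-isomorphic.

For $\lambda+\mu-\nu\in\Z J$, let $\Delta=\Delta^\nu_{\lambda\mu}\colon V_{\nu,a+b}\to V_{\lambda,a}\otimes V_{\mu,b}$ be $C'^{-1/2}$ times the given comultiplication. Then $\Delta^*\Delta=c^{J,\nu}_{\lambda\mu}$. These morphisms are still coassociative, since products of the $P_\lambda$ are triangular. In particular, $\lft:=\Delta^\mu_{0\mu}$ and $\rgt:=\Delta^\mu_{\mu0}$ are isometries. We claim that
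\begin{equation}\label{eq-frobenius}
(\Delta^*\otimes1)(1\otimes\rgt)=\rgt\Delta^*,\qquad(1\otimes\Delta^*)(\lft\otimes1)=\lft\Delta^*.
\end{equation}
Consider the first equation on $V_{\lambda,a}\otimes V_{\mu,b+c}$, with values in $V_{\nu,a+b}\otimes V_{0,c}$. By coassociativity, its right-hand side is $\rgt\rgt^*$ applied to the left-hand side. Taking a partial trace, we see that the values of $\Tr(f^*f)$ for the two sides are asymptotic to $c^{J,\nu}_{\lambda\mu}$ times
\[
\frac{d_{\nu,a+b}\,d_{\mu,b+c}}{d_{\mu,b}}\qquad\text{and}\qquad d_{\nu,a+b+c},
\]
where $d_{\mu,a}:=d_{\mu+aN\zeta}$. Their ratio tends to $1$ by Lemma~\ref{lem-asymptotics}, which proves the claim. The second equation is its mirror image.

We now make the $V_{0,a}$ into a unit, as one does for bimodules over a Frobenius algebra. Let $w=\mu_1\cdots\mu_m$ be a word. On $V_{\mu_1,a_1}\otimes\dots\otimes V_{\mu_m,a_m}$, let $s_i:=(1\otimes\lft^*)(\rgt\otimes1)$ move one unit of degree from the $i$-th factor to the next. For large degrees, coassociativity and \eqref{eq-frobenius} give
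\[
s_i^*s_i^2=s_i=s_i^2s_i^*,\qquad s_is_j=s_js_i,\qquad s_is_j^*=s_j^*s_i\quad(i\ne j).
\]
So the $s_i$ are partial isometries, and they act as commuting unitaries between their common supports. Up to canonical unitaries, this support therefore depends only on $w$ and the total degree $a$. We call it $W_w(a)$. It inherits the isometries $\lft$ and $\rgt$ from its first and last factor.

Define a morphism $W_w\to W_{w'}$ to be a bounded family $f_a\colon W_w(a)\to W_{w'}(a)$, given for large $a$, that commutes with $\lft,\rgt$ and their adjoints. For two such families, $f_a\otimes g_b$ commutes with the $s_i$ at the junction and with its adjoint. This defines a tensor product with $W_w\otimes W_{w'}=W_{ww'}$. The object $W_0$ is a unit with constraints $\lft,\rgt$, because \eqref{eq-frobenius} gives $s_1=\lft\lft^*$ on $V_{0,a}\otimes V_{\mu,b}$ and $s_1=\rgt\rgt^*$ on $V_{\mu,a}\otimes V_{0,b}$. After completing, we have a $C^*$-tensor category in which the $W_\mu$ are simple and pairwise non-isomorphic. Coassociativity gives $s_1\Delta=\Delta$. Together with \eqref{eq-frobenius}, this shows that $\Delta$ defines a morphism $W_\nu\to W_\lambda\otimes W_\mu$.

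It remains to find the duals and dimensions. Let $\mu^*$ be the dual weight for $J$, and let $r,\bar r$ be the isometries proportional to $\Delta^0_{\mu\mu^*},\Delta^0_{\mu^*\mu}$. Then $(r^*\otimes1)(1\otimes\bar r)$ is a scalar $z$ on $W_\mu$. Computing $\Tr(f^*f)$ for this morphism $V_{\mu,a}\otimes V_{0,b+c}\to V_{0,a+b}\otimes V_{\mu,c}$ by partial traces, we get
\[
|z|^2=\lim\frac{d_{0,a+b}\,d_{0,b+c}}{d_{\mu^*,b}\,d_{\mu,a+b+c}}=(d_\mu^J)^{-2},
\]
since $\mu+\mu^*\in\Z J$. Hence $W_\mu$ has the dual $W_{\mu^*}$ and dimension $d^J_\mu$.
\end{proof}

\section{Classification}\label{sec-classification}
\begin{theorem}\label{thm-necessary}
Assume that the Macdonald--Koornwinder polynomials $P_\lambda$ are geometric. Let $J$ be a subdiagram of type $\mathsf{A}_{n-1}$, $n\ge2$, with parameters $q$ and $t=q^k$. Then $k$ satisfies \eqref{eq-list}.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem-system}, Proposition~\ref{prop-levi} and Theorem~\ref{thm-braiding}, there is a cubic trace with $p=q^{-k}$ and $\{T_1,T_2\}=\{t^n,qpt^n\}$. It satisfies \eqref{eq-hypothesis} unless $k=1$. If $k<1$, then $qp<1$, and Theorem~\ref{thm-descent} gives $(qp)^2=q$, i.e.\ $k=\frac12$.

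Let $k>1$. Theorem~\ref{thm-descent} produces a cubic trace with parameters $(q,p')$, where $p'=q^{-(k-1)}$, and with
\[
\{T_1,T_2\}=\{p'^{-2},\,t^{n-1}\}.
\]
If $n=2$, then $t=qp'\cdot p'^{-2}$, so this is a trace of the form we started with, for $k-1$ in place of $k$. Repeating the step until $k\le1$, we find $k\in\frac12\N$.

Let $n\ge3$ and $k\ne2$. Since $p't^{n-1}=qt^{n-2}<1$, the new trace satisfies \eqref{eq-hypothesis} again. By Theorem~\ref{thm-descent}, either $t^{n-1}=qp'\cdot p'^{-2}$ or $p'^{-2}=qp'\cdot t^{n-1}$. The first equation says $n=2$. The second says $k(4-n)=4$, so $n=3$ and $k=4$.
\end{proof}

\begin{corollary}
If the Macdonald polynomials of a reduced root system are geometric, then $t_\alpha=q_\alpha^{m_\alpha/2}$ with positive integers $m_\alpha$.
\end{corollary}

\begin{theorem}\label{thm-main}
Let $n\ge2$, $0<q<1$ and $t=q^k$ with $k>0$. The following are equivalent:
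\begin{enumerate}
\item the Macdonald polynomials of type $\mathsf{A}_{n-1}$ are geometric;
\item the Koornwinder polynomials of rank $n$ are geometric for some $(a,b,c,d)$;
\item $k$ satisfies \eqref{eq-list}.
\end{enumerate}
\end{theorem}
\begin{proof}
Both (1) and (2) imply (3) by Theorem~\ref{thm-necessary}. The converse is known. For a real deformation parameter in $(0,1)$, a QSP coideal subalgebra can be chosen $*$-invariant \cite{Le00, DM20}, so that Remark~\ref{rem-coideal} applies. By \cite{Le04} and \cite[Theorem~7.2, \S9]{Sch26}, its ZSF are the required polynomials for the following Satake types:
\[
\begin{array}{c|ccccc}
k&\frac12&1&2&4\ (n=3)&\frac12\N\ (n=2)\\\hline
\text{(1)}&\mathsf{AI}&\operatorname{diag}(\mathsf{A})&\mathsf{AII}&\mathsf{EIV}&\mathsf{BII},\mathsf{DII}\\
\text{(2)}&\mathsf{CI}&\mathsf{AIII}&\mathsf{DIII}&\mathsf{EVII}&\mathsf{BI},\mathsf{DI}.
\end{array}\qedhere
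\]
\end{proof}

\begin{remark}
Outside type $\mathsf{A}$, Theorem~\ref{thm-necessary} does not determine all geometric parameters. In types $\mathsf{D}$ and $\mathsf{E}$, the values $k=\frac12,1$ come from QSP, and $k=2$ is the only value that we leave undecided. We do not restrict $(a,b,c,d)$, or the way in which the multiplicities of two root lengths can be combined. The normalisation at $x_0$ is part of Definition~\ref{def-geometric}, and the proofs use both unitarity and $0<q<1$.
\end{remark}

\end{document}
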